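# A helical shear flow prevents blow-up in the three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth initial datum for the 3D Navier–Stokes equations on the torus becomes globally regular after one adds to it an explicit shear flow of large amplitude. The shear depends only on a bound for the $H^4$ norm of the datum. The equations are not modified: there is no noise, extra term or control force. In particular, the set of globally regular data contains balls of arbitrarily large radius. The same shear suppresses blow-up driven by any smooth force of finite duration. We also obtain a transition threshold exponent strictly below $1$ for the planar helical flow.

## 1. Introduction

### 1.1 The result

Consider
$$
\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla p=\Delta\mathbf u+f,\qquad \operatorname{div}\mathbf u=0 \tag{NS}
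$$
on $\Omega=(\mathbb R/\ell_1\mathbb Z)\times(\mathbb R/\ell_2\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$, where $\ell_1,\ell_2\le 2\pi$. Points are written $(x,y)=(x_1,x_2,y)$. Every rectangular torus, including the standard cube, and every positive viscosity reduce to this case by scaling and relabelling the axes. Set
$$
B=(\cos y,\ \sin y,\ 0),\qquad V_A=A\,B+A^{9/10}(\cos 3y,\ -\sin 3y,\ 0).
$$

**Theorem 1.** *For every $\Omega$ and $T\ge0$ there are $C_*,c_*>0$ with the following property. Let $K\ge1$ and $A\ge C_*K^{40}$. Let $u_0$ be divergence free, and suppose that*
$$
\|u_0\|_{H^4}\le K,\qquad \|f\|_{L^\infty_tH^3}\le K,\qquad f(t)=0\ \text{ for } t>T .
$$

*(a) The strong solution of (NS) with datum $V_A+u_0$ exists for all time, and it is smooth if $u_0$ and $f$ are smooth. For $t\ge T+1$,*
$$
\|\nabla_x\mathbf u(t)\|_{L^2}\le \exp\big(-c_*(A^{2/5}+t)\big).
$$
*If $u_0$ and $f$ have zero spatial mean, then $\|\mathbf u(t)-e^{t\Delta}V_A\|_{L^2}\le C_*A^{1/20}K$ for all $t\ge0$.*

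*(b) If $\ell_1,\ell_2<2\pi$, the same holds with $AB$ in place of $V_A$, and without the factor $A^{1/20}$.*

The main case is $f=0$. The theorem says nothing about the solution starting from $u_0$ itself. The exponent $40$ and the space $H^4$ have not been optimized.

### 1.2 Previous results

**Regularization by a vector field.** Flandoli and Luo [FL] proved that a projected transport noise in the vorticity equation prevents blow-up with high probability. Flandoli, Hofmanová, Luo and Nilssen [FHLN] replaced the noise by a deterministic field. Their result holds on a finite time interval, outside a set of data of small measure, and they asked whether one field can work for all data in a ball. In both papers the added field does not stretch vorticity.

The strongest result in this direction is due to Agresti [Ag]. It gives global smoothness with high probability for transport noise in the velocity equation, uniformly on balls of $H^\gamma$, $\gamma>1/2$. Agresti, Butori and Luongo [ABL] include stretching, but need logarithmic hyperdissipation.

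All these results add a term to (NS), as does regularization by fast rotation [BMN]. For scalar equations, suppression of blow-up by a prescribed flow is proved in [KX, IXZ].

**Large solutions of the unmodified equations.** Classes of large global solutions, and neighbourhoods of them, are constructed in [PRST, CG, CGP, LLZ], among other works. There the admissible perturbations are small or have a special structure. To my knowledge, it was not known that the globally regular data contain arbitrarily large balls.

**Transition thresholds.** A flow has threshold exponent at most $\gamma$ if, at small viscosity $\nu$, it is stable under perturbations of size $c\nu^\gamma$. In three dimensions the known bounds include:

- $\gamma\le1$ for Couette flow (Wei and Zhang [WZ], following [BGM]);
- $\gamma\le7/4$ for Kolmogorov flow [LWZ];
- $\gamma\le 7/4$ for the helical flow $B$, when the $y$-period is the longest (Shi and Wang [SW], in a norm different from ours).

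Exponents below $1$ have been obtained with additional physical effects, such as rotation [CDW]. The value $1$ is decisive here. After rescaling to unit viscosity, the admissible perturbations grow with the amplitude of the flow only if $\gamma<1$.

**Blow-up.** OpenAI showed that (NS) can blow up from rest with a smooth, compactly supported force; see Lei and Ren [LR, Corollary 1.3]. Unforced blow-up has been announced by Alpöge and Buckmaster, as reported in [LR]. The proof of Theorem 1 uses neither result.

### 1.3 Consequences

**Corollary 2.** *For $f=0$, the set of globally regular divergence-free $H^4$ data contains balls of every radius. Every divergence-free $H^4$ field is the sum of two globally regular data.*

Indeed, $u_0=(u_0+V_A)+(-V_A)$, and $-V_A$ evolves by the heat flow.

**Corollary 3.** *Let $\ell_1,\ell_2<2\pi$, $f=0$, and let the viscosity $\nu$ be small. If $u_0$ is divergence free, has zero mean and satisfies $\|u_0\|_{H^4}\le c\nu^{39/40}$, then the solution with datum $B+u_0$ is global, and*
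$$
\sup_{t\ge0}\|\mathbf u(t)-e^{-\nu t}B\|_{L^2}\le C\max(\nu,\|u_0\|_{H^4}).
$$

This is Theorem 1(b) with $A=1/\nu$, under the scaling $\mathbf u\mapsto\nu\,\mathbf u(\nu t)$.

The next corollary answers the question of [FHLN] with their projected transport term replaced by the full physical coupling to a background flow. There is no exceptional set and no time horizon.

**Corollary 4.** *For every $K$ there is a deterministic divergence-free field $V$, bounded in time and smooth in space, such that*
$$
\partial_tu+u\cdot\nabla u+V\cdot\nabla u+u\cdot\nabla V+\nabla p=\Delta u,\qquad \operatorname{div}u=0
$$
*has a global strong solution for every divergence-free datum with $\|u_0\|_{H^1}\le K$.*

*Proof.* Local smoothing for (NS) gives $t_0>0$ and $K'$, depending only on $K$, such that $\|u(t_0)\|_{H^4}\le K'$ when $V=0$. Take $V=\mathbf 1_{t\ge t_0}e^{(t-t_0)\Delta}V_A$. For $t\ge t_0$ the sum $u+V$ solves (NS), and Theorem 1 applies. ∎

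Finally, the compactly supported blow-up of [LR] fits into $\Omega$ after rescaling. For that force the solution starting from rest blows up. By Theorem 1, all solutions starting in a large ball around $V_A$ are global.

### 1.4 The idea

For a parallel shear, perturbations that are constant in the streamwise direction are not mixed, and they are amplified by a factor of order $A$. This is the lift-up effect. The flow $B$ has no streamwise direction, so it mixes every nonzero horizontal Fourier mode.

There is also an exact cancellation. Let $w$ and $\omega$ be the vertical velocity and vertical vorticity of the perturbation, and let $q=\Delta w$. The equations linearized at $AB$ are
$$
(\partial_t-\Delta)\omega+AB\cdot\nabla(\omega+w)=0,\qquad(\partial_t-\Delta)q+AB\cdot\nabla(q+w)=0 .
$$
Thus $\omega-q$ is a passive scalar. The equation for $q$ has the Lyapunov functional $\langle(1+\Delta^{-1})q,q\rangle$ familiar from Kolmogorov flow [LX, WZZ]. Where this functional is coercive, the pair $(\omega,q)$ is therefore bounded uniformly in $A$.

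We obtain decay by adding a Morawetz-type multiplier to the energy, in the spirit of hypocoercivity [BW, BC]. On the cube, the functional degenerates on four Fourier modes. The third harmonic in $V_A$ is chosen to damp them.

## 2. The equations for the perturbation

Constants in $\lesssim$, $\simeq$, $c$ and $C$ depend only on $\Omega$ and $T$. The amplitude $A$ is large in terms of these constants.

We use the classical local theory. For $H^4$ data and $f\in L^\infty_tH^3$ there is a unique maximal solution in $C([0,T_*);H^4)\cap L^2_{\rm loc}([0,T_*);H^5)$. It is smooth if the data are smooth, and
$$
T_*<\infty\ \Longrightarrow\ \int_0^{T_*}\|\mathbf u\|_{L^\infty}^2\,dt=\infty. \tag{2.1}
$$
This regularity justifies the energy identities below. After a time-dependent Galilean transformation, we may assume that $u_0$ and $f$ have zero spatial mean.

Put
$$
\epsilon(t)=A^{-1/10}e^{-8t},\qquad b=(\cos y+\epsilon\cos3y,\ \sin y-\epsilon\sin 3y).
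$$
Then $e^{t\Delta}V_A=Ae^{-t}(b,0)$ solves (NS) with $f=0$. For part (b) of the theorem, take $\epsilon\equiv0$ instead. A lower bound on $\epsilon$ is used only for horizontal wave vectors of length $1$, and in case (b) there are none.

Write $\mathbf u=Ae^{-t}(b,0)+u$ with $u=(v,w)$, $v=(v_1,v_2)$. Primes denote $y$-derivatives. Then
$$
\partial_tu+Ae^{-t}\big(b\cdot\nabla_xu+w\,(b',0)\big)+\nabla p=\Delta u+N,\qquad N=f-u\cdot\nabla u. \tag{2.2}
$$
Let a bar denote the average in $x$. We have $\bar w=0$ and
$$
\partial_t\bar v-\bar v''=-\partial_y\overline{w(v-\bar v)}+(\bar f_1,\bar f_2). \tag{2.3}
$$
Define
$$
\omega=\partial_1v_2-\partial_2v_1,\quad q=\Delta w,\quad F^\omega=\partial_1N_2-\partial_2N_1,\quad F^q=\Delta_xN_3-\partial_y(\partial_1N_1+\partial_2N_2).
$$

Expand in Fourier series in $x$. Until the end of Section 4 we fix a wave vector $k\neq0$ and omit it from the notation. Set
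$$
\kappa=|k|,\qquad a=Ae^{-t}\kappa,\qquad U=\frac{k\cdot b}{\kappa},\qquad G=\frac{k_1b_2'-k_2b_1'}{\kappa},\qquad\Delta=\partial_y^2-\kappa^2 .
$$
Either $\kappa\ge\kappa_0(\Omega)>1$, or $\kappa=1$ and $k\in\{\pm e_1,\pm e_2\}$. Eliminating the pressure in (2.2) gives the Squire and Orr–Sommerfeld equations
$$
\partial_t\omega+ia(U\omega+Gw)=\Delta\omega+F^\omega, \tag{2.4}
$$
$$
\partial_tq+ia(Uq-U''w)=\Delta q+F^q. \tag{2.5}
$$

For $g=\sum_ng_ne^{iny}$ we use the notation
$$
\langle g,h\rangle=\sum_n g_n\overline{h_n},\qquad\lambda_n=(n^2+\kappa^2)^{1/2},\qquad\|g\|_s^2=\sum_n\lambda_n^{2s}|g_n|^2,\qquad \|g\|=\|g\|_0 .
$$
Sequences act as Fourier multipliers, and functions of $y$ act by multiplication. Multiplication by a $C^2$ function is bounded in $\|\cdot\|_s$ for $|s|\le2$, uniformly in $\kappa$.

**Lemma 5.** *(i) There are real functions $\mu,\theta$ with*
$$
G=-\mu U''+\epsilon\theta U',\qquad\|\mu-1\|_{C^2}+\|\partial_t\mu\|_{C^0}\lesssim\epsilon,\qquad\|\theta\|_{C^2}\lesssim1.
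$$
*If $\kappa=1$, one can take $\theta=0$.*

*(ii) There is $y_*(t)$ with $|\dot y_*|\lesssim\epsilon$ such that*
$$
U(t,y+y_*)=\sin y+\epsilon\Phi,\qquad\Phi'=\Psi\cos y,
$$
*where $\Phi,\Psi$ are real trigonometric polynomials of degree at most $3$ with bounded coefficients. If $\kappa=1$, then $y_*$ is constant and $\Phi=-\sin3y$.*

*Proof.* (i) Since $\det(b',b'')=1+O(\epsilon)$, we can expand $(b_2',-b_1')$ in the basis $-b'',b'$. The coefficients are smooth in $(\epsilon,y)$ and equal $1,0$ at $\epsilon=0$. Now take the scalar product with $k/\kappa$.

For $k=\pm e_1$ and $k=\pm e_2$, use instead, respectively,
$$
\mu=\frac{\cos y-3\epsilon\cos3y}{\cos y+9\epsilon\cos3y},\qquad\mu=\frac{\sin y+3\epsilon\sin3y}{\sin y-9\epsilon\sin3y}.
$$
These are smooth because $\cos 3y/\cos y$ and $\sin3y/\sin y$ are trigonometric polynomials.

(ii) At $\epsilon=0$, $U$ is a translate of $\sin y$. By the implicit function theorem, its maximum point $y_*+\pi/2$ depends smoothly on $\epsilon$, uniformly in $k$. Since $U(y+\pi)=-U(y)$, the point $y_*-\pi/2$ is also critical. Hence $\Phi'(\pm\pi/2)=0$, so $\cos y$ divides $\Phi'$. The claim for $\kappa=1$ is read off from the formula for $b$. ∎

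Set $\zeta=\omega-\mu q$. By (2.4) and (2.5),
$$
\partial_t\zeta+iaU\zeta=\Delta\zeta-ia\epsilon\theta U'w+F^\zeta,\qquad F^\zeta=F^\omega-\mu F^q+2\mu'q'+(\mu''-\partial_t\mu)q. \tag{2.6}
$$

In Sections 3 and 4 we translate by $y_*(t)$, so that $U=\sin y+\epsilon\Phi$. This preserves the norms $\|\cdot\|_s$. It adds the *drift terms* $\dot y_*q'$ and $\dot y_*\zeta'$ to the right sides of (2.5) and (2.6).

## 3. A positive commutator

Call a real sequence $(\rho_n)$ a *symbol of order $j$* if $|\rho_n|\lesssim\lambda_n^j$ and $|\rho_{n+1}-\rho_n|\lesssim\lambda_n^{j-1}$.

**Lemma 6.** *Let $\Gamma$ be a product of boundedly many factors. Suppose each factor is a symbol or a real trigonometric polynomial with bounded degree and coefficients, and that the orders of the symbols sum to $-2$. Then*
$$
|\operatorname{Re}\langle i\Gamma g,g\rangle|\lesssim\|g\|_{-3/2}^2.
$$

*Proof.* The adjoint $\Gamma^*$ is the product in reverse order. The commutator of a symbol $\rho$ with a polynomial $\phi$ has matrix entries $(\rho_n-\rho_{n'})\phi_{n-n'}$, so it gains one power of $\lambda_n^{-1}$. Hence $\Gamma-\Gamma^*$ is a matrix of bounded bandwidth with entries $O(\lambda_n^{-3})$. ∎

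For $R\ge1$ define
$$
\Lambda_n=(n^2+R^2)^{1/2},\qquad\chi_n=\frac n{\Lambda_n},\qquad J=\tfrac12(\chi\cos y+\cos y\,\chi).
$$
The operator $J$ is self-adjoint with norm at most $1$ on $L^2$. It is bounded in $\|\cdot\|_s$ for $|s|\le 2$, uniformly in $R$ and $\kappa$. Writing $h=\cos y\,g$, put
$$
\mathcal G_R(g)=\sum_n\Lambda_n^{-3}\big(R^2|h_n|^2+|g_n|^2\big).
$$
Finally, let
$$
m=8\epsilon+A^{-11/10},\qquad M_n=1-\lambda_n^{-2},
$$
with the exception that $M_0=m$ when $\kappa=1$. Thus $0<M_n\le1$.

**Lemma 7.** *There is a constant $L\ge 8$ such that:*

1. *If $R=L\kappa$, then $2\operatorname{Re}\langle Jg,-iM\sin y\,g\rangle\le-c\,\mathcal G_R(g)$, and $\mathcal G_R(g)\gtrsim\|g\|_{-3/2}^2$.*
2. *If $R\ge L$, then $2\operatorname{Re}\langle Jg,-i\sin y\,g\rangle\le-c\,\mathcal G_R(g)+CR^{-5}\|g\|_1^2$.*
3. *If $R\ge L$, then $|\operatorname{Re}\langle Jg,i\Phi g\rangle|\lesssim\mathcal G_R(g)$.*

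*Proof.* Let $\gamma_n^\pm=(\chi_n+\chi_{n\pm1})/2$ and $\sigma_n=\gamma_n^+-\gamma_n^-\simeq R^2\Lambda_n^{-3}$. Then
$$
(Jg)_n=\tfrac12(\gamma_n^+g_{n+1}+\gamma_n^-g_{n-1}),\qquad(-i\sin y\,g)_n=\tfrac12(g_{n+1}-g_{n-1}),
$$
and
$$
\operatorname{Re}(g_{n+1}\overline{g_{n-1}})=2|h_n|^2-\tfrac12\big(|g_{n+1}|^2+|g_{n-1}|^2\big).
$$
Multiplying out and shifting indices gives, for any bounded real sequence $M$,
$$
2\operatorname{Re}\langle Jg,-iM\sin y\,g\rangle=-\sum_nM_n\sigma_n|h_n|^2-\frac12\sum_nW_n|g_n|^2, \tag{3.1}
$$
where
$$
W_n=M_{n+1}\chi_n^+-M_{n-1}\chi_n^-,\qquad\chi_n^\pm=\tfrac14(3\chi_n+2\chi_{n\pm1}-\chi_{n\pm2}).
$$

As a function of a real variable $n$, $\chi$ satisfies $|\chi^{(j)}|\lesssim R^2\Lambda^{-2-j}$ for $1\le j\le4$, and $\chi'''=R^2(12n^2-3R^2)\Lambda^{-7}$. Taylor's formula gives
$$
\chi_n^+-\chi_n^-=-\tfrac12\chi'''(n)+O(\Lambda_n^{-4}),\qquad \tfrac12(\chi_n^++\chi_n^-)=\chi_n+O(\Lambda_n^{-2}).
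$$
Therefore
$$
W_n=\frac{M_{n+1}+M_{n-1}}2\left(\frac{R^2(3R^2-12n^2)}{2\Lambda_n^7}+O(\Lambda_n^{-4})\right)+(M_{n+1}-M_{n-1})\left(\frac n{\Lambda_n}+O(\Lambda_n^{-2})\right). \tag{3.2}
$$

*Part 1.* We have $\frac14\le\frac12(M_{n+1}+M_{n-1})\le1$. The difference $M_{n+1}-M_{n-1}$ has the sign of $n$ and vanishes at $n=0$. So for large $L$ the second term of (3.2) is nonnegative.

If $|n|\le R/4$, the first term is at least $c\Lambda_n^{-3}$.

If $|n|>R/4$, the first term is at least $-(\frac32+O(L^{-1}))\Lambda_n^{-3}$, because $R^2n^2\le\Lambda_n^4/4$. In this range
$$
M_{n+1}-M_{n-1}=\frac{4n}{\lambda_{n+1}^2\lambda_{n-1}^2}=\frac{4+O(L^{-1})}{n^3},
$$
so the second term is at least $(4-O(L^{-1}))\Lambda_n^{-3}$.

Thus $W_n\gtrsim\Lambda_n^{-3}\simeq\lambda_n^{-3}$ for all $n$, once $L$ is fixed large enough. Also $M_n\gtrsim1$, unless $\kappa=1$ and $n=0$. In that case $R=L$, and the missing term $|h_0|^2$ is bounded by $|g_1|^2+|g_{-1}|^2$. Part 1 now follows from (3.1).

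*Part 2.* Use (3.1) and (3.2) with $M\equiv1$. For $|n|\le R/4$ we have $W_n\gtrsim\Lambda_n^{-3}$. For $|n|>R/4$ we have $|W_n|+\Lambda_n^{-3}\lesssim R^{-5}n^2$.

*Part 3.* Since $\Phi$ commutes with $\cos y$,
$$
2\operatorname{Re}\langle Jg,i\Phi g\rangle=\operatorname{Re}\langle i[\chi,\Phi]g,h\rangle.
$$
Taylor's formula and the identity $\Phi'g=\Psi h$ give
$$
(i[\chi,\Phi]g)_n=R^2\Lambda_n^{-3}(\Psi h)_n+O(R^2\Lambda_n^{-4})\sum_{|j|\le3}|g_{n-j}|.
$$
Apply Cauchy–Schwarz, using $R^2\Lambda_n^{-5}\le\Lambda_n^{-3}$. ∎

## 4. Linear estimates

If $\kappa=1$, let $\beta=q_0$ be the $y$-average of $q$. If $\kappa>1$, let $\beta=0$. Put $q^\perp=q-\beta$ and
$$
\mathcal D^q=\|q^\perp\|_1^2+a\|q^\perp\|_{-3/2}^2+(m+am^2)|\beta|^2.
$$

**Proposition 8.** *There is a time-dependent quadratic form $\mathcal L^q\simeq\|q^\perp\|^2+m|\beta|^2$ such that, for $t\ge0$ and any splitting $F^q=F^{(1)}+F^{(2)}$,*
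$$
\frac d{dt}\mathcal L^q+c\,\mathcal D^q\le C\|F^{(1)}\|_{-1}^2+Ca^{-1}\|F^{(2)}\|_{3/2}^2 .
$$

*Proof.* Let $\tau_n=(\lambda_n^2-1)^{-1}$, except that $\tau_0=0$ when $\kappa=1$. Both $\tau$ and $M-1$ are symbols of order $-2$. Put $S=\Phi+(\Phi+\Phi'')\tau$, and define
$$
Q=q+20\epsilon\beta\cos2y,\qquad g=MQ.
$$

**Step 1: the equation for $Q$.** We claim that
$$
\partial_tQ=-ia(\sin y+\epsilon S)g+\Delta Q+\widetilde F+r, \tag{4.1}
$$
with $\widetilde F$ and $r$ as follows.

If $\kappa>1$, then $Q=q$, $g=q+w$ and $w=-\tau g$. Hence $Uq-U''w=(\sin y+\epsilon S)g$, and (4.1) holds with $\widetilde F=F^q$ and $r=\dot y_*q'$.

If $\kappa=1$, then $q+w=Mq^\perp$ and $M_{\pm2}=4/5$, so
$$
g=Mq^\perp+\beta(m+16\epsilon\cos2y).
$$
In particular,
$$
8\epsilon|\beta|\le m|\beta|=|g_0|,\qquad\|q^\perp\|_s\lesssim\|g\|_s\quad(|s|\le2). \tag{4.2}
$$
Here $\Phi+\Phi''=8\sin3y=8\sin y\,(1+2\cos2y)$. Therefore
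$$
\begin{aligned}
Uq-U''w&=(\sin y+\epsilon S)Mq^\perp+8\epsilon\beta\sin y\,(1+2\cos 2y)\\
&=(\sin y+\epsilon S)g-A^{-11/10}\beta\sin y-\epsilon\beta\,S(m+16\epsilon\cos2y).
\end{aligned}
$$
Averaging (2.5) in $y$ now gives $|\dot\beta+\beta-F^q_0|\lesssim a\|g\|_{-3/2}$. So (4.1) holds with $\widetilde F=F^q+20\epsilon F^q_0\cos2y$, and with $r$ a trigonometric polynomial of degree at most $5$ satisfying
$$
\|r\|\lesssim a\epsilon\|g\|_{-3/2}+(aA^{-11/10}+\epsilon)|\beta|. \tag{4.3}
$$

**Step 2: the functional.** Take $R=L\kappa$, so that $\chi$ is a symbol of order $0$. For a small constant $\delta>0$ define
$$
\mathcal L^q=\langle MQ,Q\rangle+\delta\langle Jg,g\rangle,\qquad\mathcal V=\sum_n\lambda_n^2M_n|Q_n|^2,\qquad\mathcal G=\mathcal G_R(g).
$$
The stated equivalence for $\mathcal L^q$ follows from $\|g\|^2\le\langle MQ,Q\rangle$ and $\epsilon^2\le m$. We have $\mathcal V\ge\|g\|_1^2$ and $\mathcal V\ge m|\beta|^2$. By Lemma 7(1) and (4.2), $\mathcal D^q\lesssim\mathcal V+a\mathcal G$.

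Differentiating gives
$$
\frac d{dt}\mathcal L^q=2\operatorname{Re}\langle g+\delta MJg,\partial_tQ\rangle+\dot m|\beta|^2+2\delta\operatorname{Re}\langle Jg,\dot m\beta\rangle.
$$
Since $\dot m=-64\epsilon$, the last two terms are at most $C\epsilon|\beta|\|g\|\lesssim\epsilon^{1/2}\mathcal V$. We insert (4.1) into the first term and estimate each contribution.

- The term $\Delta Q$ contributes at most $(-2+C\delta)\mathcal V$. Fix $\delta$ so that this is at most $-\mathcal V$.

- The term $-ia\sin y\,g$ contributes at most $-c\delta a\mathcal G$, by Lemma 7(1).

- The term $-ia\epsilon Sg$ contributes at most $Ca\epsilon\mathcal G$. To see this, write $M=1+(M-1)$ and expand $S$. The pairing $\operatorname{Re}\langle g,i\Phi g\rangle$ vanishes, and $\operatorname{Re}\langle Jg,i\Phi g\rangle$ is covered by Lemma 7(3). Every other pairing contains $\tau$ or $M-1$, and is covered by Lemma 6.

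- The term $r$ contributes at most $C\epsilon\mathcal V$ if $\kappa>1$. If $\kappa=1$, it contributes at most $C\|r\|\|g\|_{-3/2}$. In that case $a\le A$ and $m\ge A^{-11/10}$, so
$$
aA^{-11/10}|\beta|\le A^{-1/20}a^{1/2}(m|\beta|^2)^{1/2}.
$$
By (4.3), the contribution is at most $CA^{-1/20}(\mathcal V+a\mathcal G)$.

- The term $\widetilde F$ contributes at most $C\|F^{(1)}\|_{-1}\mathcal V^{1/2}+C\|F^{(2)}\|_{3/2}\mathcal G^{1/2}$.

For large $A$ the error terms are absorbed, and Young's inequality finishes the proof. ∎

On $[0,T+1]$ we have $a\simeq A\kappa$. When modes with $\kappa=1$ are present, we also have $m\simeq\epsilon\simeq A^{-1/10}$ there.

**Proposition 9.** *On $[0,T+1]$ there are quadratic forms $\mathcal L^\zeta\simeq\|\zeta\|^2$ and $\mathcal D^\zeta\gtrsim\|\zeta\|_1^2+A^{2/5}\|\zeta\|^2$ such that*
$$
\frac d{dt}\mathcal L^\zeta+c\,\mathcal D^\zeta\le C\big(\mathcal D^q+\|F^\omega\|_{-1}^2+\|F^q\|_{-1}^2\big).
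$$

*Proof.* Now take $R=(A\kappa)^{1/5}$, so that $a\le R^5\lesssim a$. Define
$$
\mathcal L^\zeta=\|\zeta\|^2+\delta\langle J\zeta,\zeta\rangle,\qquad\mathcal D^\zeta=\|\zeta\|_1^2+a\,\mathcal G_R(\zeta).
$$
Since $n^2+a\Lambda_n^{-3}\gtrsim R^2$, we have $\mathcal D^\zeta\gtrsim R^2\|\zeta\|^2$.

Differentiate $\mathcal L^\zeta$ using (2.6). Choose $\delta$ small and then $A$ large. By Lemma 7(2) and 7(3), the transport, viscous and drift terms together contribute at most $-c\mathcal D^\zeta$. The term $F^\zeta$ contributes at most $C\|F^\zeta\|_{-1}\|\zeta\|_1$, where
$$
\|F^\zeta\|_{-1}^2\lesssim\|F^\omega\|_{-1}^2+\|F^q\|_{-1}^2+\epsilon^2\|q\|_1^2,\qquad\epsilon^2\|q\|_1^2\lesssim\mathcal D^q.
$$

It remains to treat $-ia\epsilon\theta U'w$, which is present only if $\kappa>1$. Write $\theta U'w=\cos y\,\psi$ with $\psi=\theta(1+\epsilon\Psi)w$, and let $h=\cos y\,\zeta$. The commutator $[\cos y,\chi]$ has norm $O(R^{-1})$ on $L^2$, so
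$$
\cos y\,(\zeta+\delta J\zeta)=(1+\delta\cos y\,\chi)h+O_{L^2}(R^{-1}\|\zeta\|).
$$
The contribution of this term is therefore bounded by a constant times
$$
a\epsilon\|R^{-1}\Lambda^{3/2}\psi\|\,\mathcal G_R(\zeta)^{1/2}+a\epsilon R^{-1}\|\psi\|\|\zeta\|\ \lesssim\ \epsilon a^{1/2}\|R^{-1}\Lambda^{3/2}\psi\|\,(\mathcal D^\zeta)^{1/2}.
$$
We have $R^{-2}\Lambda_n^3\lesssim R+R^{-2}\lambda_n^3$ and $\epsilon^2R\le\kappa^{1/5}\le\lambda_n$. Hence
$$
\epsilon^2a\|R^{-1}\Lambda^{3/2}\psi\|^2\lesssim\epsilon^2aR\|w\|^2+aR^{-2}\|w\|_{3/2}^2\le a\|q\|_{-3/2}^2+a^{3/5}\|q\|_{-1/2}^2\lesssim\mathcal D^q.
$$
The last step uses $a^{3/5}\lambda^{-1}=(a\lambda^{-3})^{3/5}(\lambda^2)^{2/5}$. Young's inequality finishes the proof. ∎

## 5. The nonlinear terms

From now on a subscript $k$ denotes the horizontal Fourier coefficient. With $\langle k\rangle=(1+|k|^2)^{1/2}$, define
$$
\|g\|_X^2=\sum_k\langle k\rangle^4\|g_k\|^2,\qquad\|g\|_Y^2=\sum_k\langle k\rangle^4\|g_k\|_{L^\infty_y}^2.
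$$
The lattice of wave vectors is two-dimensional, so $\sum_k\langle k\rangle^{-4}<\infty$. Young's convolution inequality gives
$$
\|gh\|_X\lesssim\|g\|_Y\|h\|_X,\qquad\|g\|_{L^\infty}\lesssim\|g\|_Y\lesssim\|g\|_X+\|\partial_yg\|_X. \tag{5.1}
$$
Put
$$
Z_0=\|(\omega,q)\|_X,\qquad Z_1=\|\nabla(\omega,q)\|_X,\qquad P=\|\partial_yu\|_X .
$$
Note that $Z_0\le Z_1$. The horizontal curl and divergence of $v$ are $\omega$ and $-\partial_yw$. Together with the inequality $\|g_k\|_{L^\infty_y}^2\lesssim\|g_k\|\|g_k\|_1$ for $k\neq0$, this gives
$$
\begin{gathered}
\|\nabla_xu\|_X+\|\nabla^2w\|_X+\|\nabla_xw\|_Y\lesssim Z_0,\\
\|\nabla_xu\|_Y^2\lesssim Z_0Z_1,\qquad\|u\|_Y^2\lesssim Z_0Z_1+\|\bar v\|_{L^\infty}^2 .
\end{gathered}\tag{5.2}
$$

**Lemma 10.** *The quantity $\mathcal N=\sum_{k\ne0}\langle k\rangle^4\big(\|F_k^\omega\|_{-1}^2+\|F_k^q\|_{-1}^2\big)$ satisfies*
$$
\mathcal N\lesssim\big(Z_0Z_1+\|\bar v\|_{L^\infty}^2\big)Z_0^2+\|\nabla_xw\|_Y^2P^2+\|f\|_{H^3}^2.
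$$

*Proof.* The bound for the terms containing $f$ is immediate, so suppose $f=0$. Summing over $i,j\in\{1,2\}$ and using $\operatorname{div}u=0$, we find
$$
F^\omega=-\operatorname{div}(u\omega)+\omega\,\partial_yw-\partial_1w\,\partial_yv_2+\partial_2w\,\partial_yv_1,
$$
$$
F^q=\partial_y\big(\partial_iv_j\,\partial_jv_i-u\cdot\nabla\partial_yw+\nabla_xw\cdot\partial_yv\big)-\partial_i\big(\partial_iu\cdot\nabla w+u\cdot\nabla\partial_iw\big).
$$
Recall that $\partial_yw=-\operatorname{div}_xv$. Each term is thus at most one derivative of a product of one of the forms
$$
\nabla_xu\otimes\nabla_xu,\qquad u\otimes(\omega,\nabla^2w),\qquad\nabla_xw\otimes\partial_yv.
$$
The norm $\|\cdot\|_{-1}$ absorbs that derivative. Apply (5.1) with the first factor in $Y$, and then (5.2). ∎

## 6. Proof of Theorem 1

### 6.1 The interval $[0,T+1]$

For a large constant $C_1$, set
$$
\mathcal E=\sum_{k\neq0}\langle k\rangle^4(C_1\mathcal L_k^q+\mathcal L_k^\zeta),\qquad\mathcal D=\sum_{k\ne0}\langle k\rangle^4(\mathcal D_k^q+\mathcal D_k^\zeta).
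$$
Proposition 8 with $F^{(2)}=0$ and Proposition 9 give
$$
\dot{\mathcal E}+c\mathcal D\le C\mathcal N. \tag{6.1}
$$

We record what $\mathcal E$ and $\mathcal D$ control. We have $\lambda^2+a\lambda^{-3}\ge a^{2/5}$. For $\kappa=1$ we also have $m\simeq A^{-1/10}$ and $am^2\simeq A^{4/5}$. Since $\omega_k=\zeta_k+\mu_kq_k$, it follows that
$$
Z_0^2\lesssim A^{1/10}\mathcal E,\qquad\mathcal E\lesssim Z_0^2\lesssim A^{-2/5}\mathcal D,\qquad Z_1^2\lesssim\mathcal D. \tag{6.2}
$$

The factor $A^{1/10}$ comes only from the $\beta_k$, so it is absent in case (b). In general,
$$
\|\omega_k-\beta_k\|\lesssim\|\zeta_k\|+\|q_k^\perp\|+\epsilon|\beta_k|.
$$
Since $\beta_k$ is constant in $y$, the loss disappears when we subtract the $y$-average $\langle u\rangle_y$:
$$
\|u-\langle u\rangle_y\|_X^2\lesssim\mathcal E+\|\bar v\|^2. \tag{6.3}
$$

Next we claim that
$$
\|\nabla_xw\|_Y^2\lesssim A^{-3/4}\mathcal D. \tag{6.4}
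$$
The form $\mathcal D_k^q$ controls the Fourier coefficients of $\Delta^{-1}q_k^\perp$ with the weight $\lambda_n^6+a\lambda_n\ge a^{3/4}\lambda_n^{9/4}$. By Cauchy–Schwarz,
$$
\kappa^2\|\Delta^{-1}q_k^\perp\|_{L^\infty_y}^2\le\kappa^2a^{-3/4}\Big(\sum_n\lambda_n^{-9/4}\Big)\mathcal D_k^q\lesssim A^{-3/4}\mathcal D_k^q.
$$
Also $|\beta_k|^2\lesssim A^{-4/5}\mathcal D_k^q$. This proves (6.4).

**The bootstrap assumption.** Let $H=\mathcal E+\|\bar v\|^2$, so that $H(0)\lesssim K^2$. Let $K_1=C_2K$, with $C_2\ge1$ to be chosen. Suppose that $H\le K_1^2$ on some interval $[0,t_1]\subset[0,T+1]\cap[0,T_*)$, and that $K_1\le A^{1/40}$. The constants in Steps 1 and 2 do not depend on $C_2$. By (6.2), $Z_0\lesssim A^{1/20}K_1$.

**Step 1: the vertical gradient.** Differentiate (2.2) in $y$ and pair with $\partial_yu$ in $X$. The pressure and the term $b\cdot\nabla_x\partial_yu$ drop out. By (5.1) and (5.2),
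$$
\|u\cdot\nabla u\|_X\lesssim\|v\|_Y\|\nabla_xu\|_X+\|w\|_YP\lesssim Z_0(Z_0+P).
$$
Hence
$$
\frac d{dt}P^2+\|\partial_y^2u\|_X^2\lesssim AZ_0P+Z_0^2(Z_0+P)^2+K^2.
$$
Interpolation and (6.3) give $P^2\lesssim K_1\|\partial_y^2u\|_X$. Write $P=\rho A^{7/20}K_1$. Whenever $\rho\ge1$, we obtain
$$
\frac d{dt}P^2\le A^{7/5}K_1^2\,(-c\rho^4+C\rho^2).
$$
Since $P(0)\lesssim K$, the ratio $\rho$ stays bounded. Thus on $[0,t_1]$,
$$
P\lesssim A^{7/20}K_1,\qquad\|\bar v\|_{L^\infty}^2\lesssim\|\bar v\|\,P\lesssim A^{7/20}K_1^2. \tag{6.5}
$$

**Step 2: closing the estimate.** By (6.2), (6.4) and (6.5), the three nonlinear terms in Lemma 10 satisfy
$$
\begin{aligned}
Z_0^3Z_1&\lesssim A^{1/10-1/5}K_1^2\,\mathcal D,\\
\|\bar v\|_{L^\infty}^2Z_0^2&\lesssim A^{7/20-2/5}K_1^2\,\mathcal D,\\
\|\nabla_xw\|_Y^2P^2&\lesssim A^{7/10-3/4}K_1^2\,\mathcal D.
\end{aligned}
$$
Each exponent is at most $-1/20$. From (2.3) and Poincaré's inequality,
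$$
\frac d{dt}\|\bar v\|^2\le C\big(\|w\|_Y^2Z_0^2+\|f\|_{H^3}^2\big)\le C\big(A^{1/10-3/4}K_1^2\,\mathcal D+\|f\|_{H^3}^2\big).
$$
If $A^{-1/20}K_1^2$ is small enough, (6.1) therefore yields
$$
\dot{\mathcal E}+c\mathcal D\le C\|f\|_{H^3}^2,\qquad\dot H\le C\|f\|_{H^3}^2. \tag{6.6}
$$
So $H\le C_3K^2$ on $[0,t_1]$, with $C_3\geq 1$ independent of $C_2$.

Choose $C_2^2=2C_3$. Since $A^{-1/20}K_1^2\le C_2^2C_*^{-1/20}$, the required smallness holds once $C_*$ is large. By continuity, $H\le C_3K^2$ and (6.5) hold on all of $[0,T+1]\cap[0,T_*)$.

On this interval $\|u\|_{L^\infty}\lesssim Z_0+P$ is bounded, so $T_*>T+1$ by (2.1).

For $T<t\le T+1$, (6.2) and (6.6) give $\dot{\mathcal E}+cA^{2/5}\mathcal E\le0$. Absorbing powers of $A$ into the exponential,
$$
Z_0^2\le\exp(-cA^{2/5})\qquad\text{on }[T+\tfrac12,\,T+1]. \tag{6.7}
$$

### 6.2 The interval $[T+1,\infty)$

The solution is now exponentially close to a shear flow. We show that it stays close while the shear decays. For $t\ge T+\frac12$ let
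$$
s(t)=e^{(t-T-1/2)\partial_y^2}\,\bar v(T+\tfrac12),\qquad z=\bar v-s,\qquad\tilde u=u-(s,0).
$$
The function $s$ has zero mean, so heat smoothing gives $\|s(t)\|_{H^4}\lesssim Ke^{-t}$ for $t\ge T+1$. By (2.3),
$$
\frac d{dt}\|z\|^2+\|z'\|^2\lesssim Z_0^4,\qquad z(T+\tfrac12)=0. \tag{6.8}
$$
Define
$$
\mathcal F=\sum_{k\ne0}\langle k\rangle^4\big(\mathcal L_k^q+A^{-4}\|\omega_k\|^2\big)+\|z\|^2,
$$
$$
\mathcal H=\sum_{k\ne0}\langle k\rangle^4\big(\mathcal D_k^q+A^{-4}\|\omega_k\|_1^2\big)+\|z'\|^2.
$$
Since $m\ge A^{-11/10}$ at all times,
$$
\mathcal F\lesssim\mathcal H,\qquad Z_0^2\lesssim A^4\mathcal F,\qquad Z_1^2\lesssim A^4\mathcal H.
$$
By (6.7) and (6.8), $\mathcal F(T+1)\le\exp(-cA^{2/5})$.

Split the nonlinearity as
$$
u\cdot\nabla u=s\cdot\nabla_x\tilde u+w\,(s',0)+\tilde u\cdot\nabla\tilde u.
$$
Let $\widehat F^\omega,\widehat F^q$ be the contributions of the last term to $F^\omega,F^q$. The field $\tilde u$ has the same $\omega$ and $q$ as $u$, and $\|\partial_y\tilde u\|_X\lesssim Z_1+\|z'\|$. Lemma 10 applied to $\tilde u$ gives
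$$
\sum_{k\neq0}\langle k\rangle^4\big(\|\widehat F_k^\omega\|_{-1}^2+\|\widehat F_k^q\|_{-1}^2\big)+Z_0^4\lesssim Z_0^2\big(Z_1^2+\|z'\|^2\big)\lesssim A^8\mathcal F\mathcal H. \tag{6.9}
$$

The terms containing $s$ contribute $-i(k\cdot s)q_k+i(k\cdot s'')w_k$ to $F_k^q$. We split this according to $q_k=q_k^\perp+\beta_k$.

The part involving $q_k^\perp$ has squared $\|\cdot\|_{-1}$ norm at most $CK^2e^{-2t}\mathcal L_k^q$. We put it in $F^{(1)}$, together with $\widehat F_k^q$.

The remaining part is $F^{(2)}=-i\beta_k\,k\cdot(s+s'')$, which is present only for $\kappa=1$. It satisfies
$$
a^{-1}\|F^{(2)}\|_{3/2}^2\lesssim A^{-1}K^2e^{-t}|\beta_k|^2\lesssim A^{1/10}K^2e^{-t}\mathcal L_k^q.
$$
Since $K^2\le A^{1/20}$, Proposition 8 gives
$$
\frac d{dt}\mathcal L_k^q+c\mathcal D_k^q\le CA^{3/20}e^{-t}\mathcal L_k^q+C\|\widehat F_k^q\|_{-1}^2. \tag{6.10}
$$

In (2.4), transport by the real shear $Ae^{-t}b+s$ is skew-adjoint. The plain energy estimate gives
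$$
\frac d{dt}\|\omega_k\|^2+\|\omega_k\|_1^2\lesssim A^2\|q_k\|^2+\|\widehat F_k^\omega\|_{-1}^2\lesssim A^{31/10}\mathcal D_k^q+\|\widehat F_k^\omega\|_{-1}^2. \tag{6.11}
$$
After multiplication by $A^{-4}$, the first term on the right is absorbed by the dissipation in (6.10). Combining (6.8)–(6.11),
$$
\dot{\mathcal F}+c\mathcal H\le CA^{3/20}e^{-t}\mathcal F+CA^8\mathcal F\mathcal H. \tag{6.12}
$$

As long as $CA^8\mathcal F\le c/2$, Gronwall's inequality gives
$$
\mathcal F(t)\le\exp\big(CA^{3/20}-cA^{2/5}-c(t-T-1)\big).
$$
Because $3/20<2/5$, this bound keeps $CA^8\mathcal F$ below $c/4$ for large $A$. By continuity it holds on all of $[T+1,T_*)$. Integrating (6.12) then gives $\int_{T+1}^{T_*}\mathcal H\,dt<\infty$.

Finally,
$$
\|\tilde u\|_{L^\infty}^2\lesssim Z_1^2+\|z'\|^2\lesssim A^4\mathcal H,
$$
and the shear $Ae^{-t}b+s$ is bounded. By (2.1), $T_*=\infty$.

The decay estimate in Theorem 1 follows from $\|\nabla_x\mathbf u\|_{L^2}^2\lesssim Z_0^2\lesssim A^4\mathcal F$. The bound on $\mathbf u-e^{t\Delta}V_A$ follows from $\|u\|_{L^2}\lesssim Z_0+\|\bar v\|$, using (6.2) and $H\lesssim K^2$ on $[0,T+1]$, and the bounds on $s$ and $\mathcal F$ afterwards. This proves both parts of Theorem 1. ∎
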